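\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Ot}{\widetilde O}
\newcommand{\B}{\mathbf B}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\size}{\operatorname{size}}
\newcommand{\load}{\operatorname{load}}
\newcommand{\capa}{\operatorname{cap}}

\begin{document}
\title{Min-Cost Flow with Subpolynomial Dependence on Treewidth,\\ and in Nearly Linear Time on Polynomially Dense Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a deterministic algorithm for min-cost flow on graphs with $m$ edges, treewidth $\tau$ and integer data bounded by $M$, running in $m\,(\tau\log m)^{o(1)}\log(mM)$ time. It does not need a tree decomposition. The previous bounds were $\Ot(m\sqrt\tau)$, due to Dong and Ye and requiring a decomposition, and $m^{1+o(1)}$, whose overhead is superpolylogarithmic however small $\tau$ is.

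For graphs with $n$ vertices, arbitrary treewidth and polynomially bounded data, we give a randomized algorithm running in $\Ot(m)+n^{1+o(1)}$ time. Min-cost flow is therefore solvable in nearly linear time whenever $m\ge n^{1+\eps}$ for a fixed $\eps>0$. This was previously known for $m\ge n^{1.5}$.
\end{abstract}

\tableofcontents

\section{Introduction}

The fastest algorithms for min-cost flow combine an interior point method (IPM) with dynamic data structures. For graphs with $n$ vertices, $m$ edges and polynomially bounded integer data, \cite{BLL21} achieved time\footnote{$\Ot(\cdot)$ hides polylogarithmic factors in $m$ and $M$. Running times count arithmetic operations at unit cost.} $\Ot(m+n^{1.5})$, and \cite{CKL22} achieved $m^{1+o(1)}$. To our knowledge, the smallest overhead in the second bound is $\exp(O(\log^{3/4}m\log\log m))$ \cite{BCK24}. The recent flow algorithms of \cite{KMPS26,LW26} are simpler, but they also have superpolylogarithmic overhead.

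A separate line of work uses small separators, following the nested dissection method of \cite{LRT79}. A \emph{tree decomposition} of a graph is a tree of vertex sets, called bags, such that every edge lies in a bag and the bags containing any one vertex form a subtree. Its width is the largest bag size minus one, and the \emph{treewidth} $\tau$ is the least possible width. Given a decomposition, linear programs can be solved in $\Ot(m\tau^2)$ time \cite{DLY21}, and in $\Ot(m\tau^{(\omega+1)/2})$ time with fast matrix multiplication \cite{GS22}. Building on the planar flow algorithm of \cite{DGG22}, Dong and Ye \cite{DY23} solved min-cost flow in $\Ot(m\sqrt\tau+S)$ expected time, where $S$ is the size of the given decomposition.

The overhead has thus been either polynomial in $\tau$ or superpolylogarithmic in $m$. Our first result avoids both.

\begin{theorem}[Main result]\label{thm:main}
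Let $G$ be a directed graph with $m$ edges whose underlying undirected graph has treewidth $\tau$. Let the demands, capacities and costs be integers of absolute value at most $M$. Given only this instance, a deterministic algorithm computes a min-cost flow in time
\[
m\,(\tau\log m)^{o(1)}\log(mM).
\]
The middle factor is $\exp(O(\log^{167/168}z\,\log\log z))$ for $z=\tau\log m$.
\end{theorem}

For polynomially bounded data and constant $\tau$, this is $m\log^{1+o(1)}m$. It beats all the bounds above by more than polylogarithmic factors when $\tau$ is superpolylogarithmic and at most $\exp(\log^{3/4}m)$.

At $\tau=n$, the bound of \cite{DY23} becomes $\Ot(m\sqrt n)$. Our second result addresses this end of the range.

\begin{theorem}[Dense graphs]\label{thm:dense}
If $m,M\le n^{O(1)}$, a randomized algorithm computes a min-cost flow with high probability in time
\[
\Ot(m)+n\exp\bigl(O(\log^{5/6}n\,\log\log n)\bigr).
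\]
\end{theorem}

In particular, max flow and bipartite matching take $\Ot(m)$ time when $m\ge n^{1+\eps}$.

The ideal statement would be $\Ot(m)$ time for every $\tau$, that is, nearly linear time on all graphs. We do not prove this. On sparse graphs of large treewidth, a factor $\tau^{o(1)}$ remains. We also do not know how to merge the two theorems into $\Ot(m+n\tau^{o(1)})$.

\section{Overview}

Both algorithms are $\ell_1$ IPMs in the sense of \cite{CKL22}. They lower a potential of size about $m$ by small steps, which are found by a data structure for approximate min-ratio cycles \cite{CKL24} or cuts \cite{BCK24}. We use these data structures as black boxes. In both algorithms, an expensive global structure is touched only after enough progress has been made to pay for it.

\paragraph{Bounded treewidth.}
We split the edges into leaves of size $r=\poly(\tau\log m)$, each with $b\ll r$ boundary vertices. Inside a leaf, min-ratio cycles cost $r^{o(1)}$ per step. Between leaves we use exact distance tables, which cost $\poly(b)$ per change. The difficulty is that a leaf changes about $r$ times per phase, and every change can alter its boundary distances.

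A leaf therefore works in \emph{windows} of $L=\poly(b)$ steps. During a window its gradients are frozen, and its lengths only grow, as in the method of Garg and K\"onemann \cite{GK07}. For each pair of boundary vertices it offers a flow to the global structure. When half of an offer has been used, the leaf makes a new one from twice as many paths. The global structure sees only $O(b^2\log L)$ offers per window.

The inflated lengths can hide good cycles. When the algorithm gets stuck, we raise the barrier weights of the inflated edges so far that they can never be significantly inflated again. Each edge then obstructs progress at most once, and the average of $O(L^2)$ stuck flows is a good next iterate. Related reweighting ideas appear in \cite{Cla95,Mad13}.

\paragraph{Dense graphs.}
Here we work with vertex potentials, as in \cite{BCK24,LW26}. Our barrier is steep enough that almost every edge has a fixed step scale throughout a phase. As in \cite{BLL21}, we detect moving edges through expander decompositions. Each expander is represented by a star, and the min-ratio cut structure sees only edges of weight at least $W=n^{o(1)}$. It is then called $\Ot(m)/W^{\Omega(1)}$ times on dense graphs.

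The expanders change as the weights change. A vertex with small weight in a changing expander gets no star edge there, and is served by a fixed star built at the start of the phase. A proximal term ensures that the approximation factor of the cut structure does not multiply the work done on the original edges.

\section{Interior point methods}

The input problem is $\min\{c^\top f:\B^\top f=d,\ 0\le f\le u\}$, where $\B^\top f$ is inflow minus outflow. We assume that it is feasible, that $G$ is connected and loopless, and that $u>0$. For lengths $\ell$, write $\|\Delta\|_\ell=\sum_e\ell_e|\Delta_e|$.

\subsection{A primal method that tolerates stale edges}\label{sec:primal}

We first remove the capacities. Replace each edge $e=(v,v')$ by a new vertex of demand $u_e$, entered from $v$ at cost $c_e$ and from $v'$ at cost $0$, and lower the demand of $v'$ by $u_e$. Then join a new root to every vertex, in both directions, at a sufficiently large cost $(mM)^{O(1)}$. Optimal flows avoid the root, and the treewidth is at most $\max(\tau,2)+1$. In the primal algorithm, $G$ and $m$ refer to this instance. Fix an optimal flow $f^*$ with entries at most $\|d\|_1$.

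\begin{definition}
A feasible flow $a>0$ is \emph{$\mu$-good} if $c^\top(a-f^*)\le4000m\mu$ and $\sum_ef^*_e/a_e\le120m$.
\end{definition}

Put $\|d\|_1+1$ units on each non-root edge, and meet the demands with at least that much on each root edge. This flow is $\mu$-good for some $\mu=(mM)^{O(1)}$.

A \emph{phase} starts from a $\mu$-good flow $a$. Write $x_e=f_e/a_e$ and $\Gamma(f)=c^\top(f-f^*)/\mu$. For weights $w_e\ge100$, define the potential, gradient and lengths
\[
\Phi(f)=\Gamma(f)+\sum_e\Bigl(x_e+\frac{w_e}{x_e}\Bigr),\qquad
g_e=\frac{c_e}\mu+\frac{1-w_e/x_e^2}{a_e},\qquad
\ell_e=\frac{1+w_e/x_e^2}{a_e}.
\]
The \emph{mass} of $e$ is $\omega_e=\ell_ef_e=x_e+w_e/x_e\ge2\sqrt{w_e}$. Hats denote these quantities at a reference value $\hat f_e$. For $\delta\le1/10$,
\begin{equation}\label{eq:stable}
|f_e-\hat f_e|\le\delta\hat f_e\quad\Longrightarrow\quad |g_e-\hat g_e|=|\ell_e-\hat\ell_e|\le3\delta\hat\ell_e.
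\end{equation}

\begin{definition}\label{def:check}
Let $L\ge1$. A \emph{checkpoint} consists of a feasible flow $f>0$, weights with $\sum_ew_e\le200m$, and a set $S$ of \emph{stale} edges. We require that $x_e\ge1/(2L)$ on $S$, and that every circulation $\Delta$ satisfies
\[
g^\top\Delta\ge-\tfrac12\|\Delta\|_\ell-L\sum_{e\in S}|\Delta_e|/f_e.
\]
\end{definition}

\begin{lemma}\label{lem:avg}
The average flow of $N=123L^2$ checkpoints with pairwise disjoint stale sets is $(3\mu/4)$-good. So is the flow of a single checkpoint with $S=\emptyset$.
\end{lemma}

\begin{proof}
Let $D_e=f_e^*/a_e$, $Z_e=(1+D_e)/2$ and $p_e=w_e/x_e^2$. Then $\sum_eZ_e\le61m$. At a checkpoint, take $\Delta=(a+f^*)/2-f$. We have $|\Delta_e|\le a_e(Z_e+x_e)$ and
\[
g^\top\Delta=\Gamma(a)/2-\Gamma(f)+\sum_e(1-p_e)(Z_e-x_e).
\]
With $\Sigma=L\sum_{e\in S}(2LZ_e+1)$, the checkpoint inequality gives
\[
\Gamma(f)+\tfrac14\sum_ep_eD_e\le\Gamma(a)/2+\tfrac32\sum_eZ_e+\sum_e\bigl(\tfrac32p_ex_e-\tfrac14p_e\bigr)+\Sigma.
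\]
Since $\frac3{2x}-\frac1{4x^2}\le\frac94$ and $w_e\ge100$, it follows that
\[
\Gamma(f)+25\sum_eD_e/x_e^2\le2542m+\Sigma.
\]
The stale sets are disjoint, so the values of $\Sigma$ sum to at most $123L^2m$. The left side therefore averages at most $3000m$, and both of its terms are nonnegative. This gives the cost bound for the average flow $\bar f$. By convexity and Cauchy--Schwarz,
\[
\sum_e\frac{f_e^*}{\bar f_e}\le\operatorname{avg}\sum_e\frac{D_e}{x_e}\le\Bigl(\sum_eD_e\Bigr)^{1/2}\Bigl(\operatorname{avg}\sum_e\frac{D_e}{x_e^2}\Bigr)^{1/2}\le120m.\qedhere
\]
\end{proof}

\subsection{A dual method with a steep barrier}\label{sec:dual}

Return to the capacitated problem, with $m,M\le n^{O(1)}$. As in \cite{CKL22}, add a root and at most one expensive edge per vertex so that the flow $u/2$ meets the demands. For potentials $y$, let $s(y)=c-\B y$ and $F(y)=\sum_eu_e|s_e(y)|$. Let $F^*=\min F$. For any optimal flow $f^*$, linear programming duality gives
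\begin{equation}\label{eq:gap}
F(y)-F^*=\sum_e\bigl(u_e|s_e(y)|+(2f_e^*-u_e)s_e(y)\bigr),
\end{equation}
and every term is nonnegative.

Fix parameters $W\ge1$ and $\bar m\ge m$, both polynomial in $n$. Let $\lambda$ be a sufficiently large multiple of $\log n$, and let $\delta=1/\lambda$. For $\mu>0$, put $\sigma_e=\mu/u_e$ and $\Gamma(y)=(F(y)-F^*)/\mu$.

\begin{definition}
Let $a_e=|s_e(y^0)|+\sigma_e$. The potentials $y^0$ are \emph{$\mu$-good} if $\Gamma(y^0)\le10\bar m$ and
\begin{equation}\label{eq:central}
\sum_e|s_e(y')|/a_e\le80\lambda^2\bigl(\bar m+\Gamma(y')\bigr)\qquad\text{for all }y'.
\end{equation}
\end{definition}

The vector $0$ is $\mu_0$-good for $\mu_0=1+\max_eu_e|c_e|$. We only use $n^{-O(1)}\le\mu\le\mu_0$. Hence $F(y^0)\le n^{O(1)}$ for all good potentials, and we can choose $\lambda$ so that $a_e/\sigma_e\le2^\lambda$ always holds.

A phase starts from $\mu$-good potentials $y^0$ and a set $E_0$ of \emph{thin} edges with $W|E_0|\le\delta\bar m$. For a real number $s$, write $x_e=(|s|+\sigma_e)/a_e$ and
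\[
p_e(s)=\begin{cases}\min\{x_e^{-\lambda},\,a_e/\sigma_e\}&e\notin E_0,\\ \min\{W/x_e,\,a_e/\sigma_e\}&e\in E_0,\end{cases}
\qquad
\varphi_e'(s)=\operatorname{sign}(s)\Bigl(\frac1{\sigma_e}-\frac{p_e(s)}{a_e}\Bigr).
\]
The function $\varphi'_e$ is continuous and nondecreasing. Let $\varphi_e(0)=0$ and $\Phi(y)=\sum_e\varphi_e(s_e(y))$. We use two regularity facts.
\begin{itemize}
\item If $e\notin E_0$, then $p_e$ is constant where $x_e\le1/2$. So $\ln p_e$ and $\ln(1+p_e)$ are $(2\lambda/a_e)$-Lipschitz in $s$, and $\varphi_e''\le2\lambda p_e/a_e^2$.
\item If $e\in E_0$, then $p_e/a_e=W/\rho_e$ for $\rho_e=\max\{|s|+\sigma_e,W\sigma_e\}$, and $\varphi_e''\le W/\rho_e^2$.
\end{itemize}

\begin{lemma}\label{lem:range}
For all $y$, we have $\Phi(y)\ge\Phi(y^0)+\Gamma(y)/2-O(\bar m)$.
\end{lemma}

\begin{proof}
Viewing $p_e$ as a function of $x$, we have $\Phi(y)-\Phi(y^0)=\Gamma(y)-\Gamma(y^0)-\sum_e\int_1^{x_e}p_e\,dx$. For $e\notin E_0$ the integral is at most $1$. By \eqref{eq:central}, $x_e\le81\lambda^2(\bar m+\Gamma(y))$. So for $e\in E_0$ the integral is at most $W(O(\lambda)+\Gamma(y)/\bar m)$. Now use $W|E_0|\le\delta\bar m$.
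\end{proof}

\begin{lemma}\label{lem:dualstep}
Let $\eps=1/(1600\lambda^3)$ and $p_e=p_e(s_e(y))$. If
\begin{equation}\label{eq:stationary}
\nabla\Phi(y)^\top\Delta\ge-\eps\sum_e\frac{1+p_e}{a_e}|(\B\Delta)_e|\qquad\text{for all }\Delta,
\end{equation}
then $y$ is $(1-\delta/4)\mu$-good.
\end{lemma}

\begin{proof}
Let $D_e,D_e^0,D_e'$ be the values of $|s_e|/a_e$ at $y$, at $y^0$ and at an arbitrary $y'$. Apply \eqref{eq:stationary} with $\Delta=y'-y$, and use $\varphi_e'(s)(s'-s)\le|\varphi'_e(s)|(|s'|-|s|)$. This gives
\begin{equation}\label{eq:vi}
\Gamma(y)+\sum_ep_e(D'_e-D_e)\le\Gamma(y')+\eps\sum_e(1+p_e)(D_e'+D_e).
\end{equation}
Put $P=\sum_ep_e$. For $e\notin E_0$ we have $p_ex_e\le p_e+1$ and $p_e(x_e-1+2\delta)\le4\delta$. The second bound holds because $x^{-\lambda}(x-1+2\delta)$ is largest at $x=(\lambda-2)/(\lambda-1)$. For $e\in E_0$, both left sides are at most $W$. Therefore
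\[
\sum_ep_eD_e\le P+2\bar m,\qquad \sum_ep_e(x_e-1+\delta)\le5\delta\bar m-\delta P.
\]
Add $\delta$ times \eqref{eq:vi} at a minimizer of $F$ to $1-\delta$ times \eqref{eq:vi} at $y^0$. Use $D_e^0\le1$ and $D_e-(1-\delta)D_e^0\le x_e-1+\delta$, and bound the unweighted sums by \eqref{eq:central}. We obtain
\[
\Gamma(y)\le(1-\delta)10\bar m+5\delta\bar m-\delta P+\eps(2P+2\bar m)+80\lambda^2\eps\,(2\bar m+\Gamma(y)).
\]
Hence $(1-\delta/20)\Gamma(y)+0.9\,\delta P\le(10-4.8\delta)\bar m$. So $\Gamma(y)\le(1-\delta/4)10\bar m$, which is the required gap bound, and $P\le12\lambda\bar m$.

Substituting these bounds and \eqref{eq:central} into \eqref{eq:vi} gives $\sum_ep_eD_e'\le20\lambda(\bar m+\Gamma(y'))$. Next, $1/x_e\le1-\delta+3p_e$. This is immediate if $x_e\ge1/(1-\delta)$, and otherwise each expression in the definition of $p_e$ is at least $1/(3x_e)$. The new scales satisfy $a'_e\ge(1-\delta/4)x_ea_e$, so
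\[
\sum_e\frac{|s_e(y')|}{a_e'}\le\frac{(1-\delta)80\lambda^2+60\lambda}{1-\delta/4}\bigl(\bar m+\Gamma(y')\bigr)=80\lambda^2\bigl(\bar m+\Gamma(y')\bigr).
\]
Decreasing $\mu$ only increases $\Gamma(y')$.
\end{proof}

\section{Nested dissection on bounded treewidth graphs}

\subsection{A separator tree without a given decomposition}

\begin{definition}
The \emph{boundary} $\partial H$ of an edge set $H$ consists of the vertices incident both to an edge in $H$ and to an edge outside $H$. A \emph{$(b,r)$-separator tree} is a binary tree of edge sets with root $E$, in which each internal node is the disjoint union of its children. Its height is less than $b$, all boundaries have size at most $b$, and each leaf has between $r/3$ and $r$ edges.
\end{definition}

\begin{theorem}\label{thm:tree}
In deterministic time $O(m\log m\log(2\tau))$, one can compute a number $b=O(\tau^{10}\log^2m)$ and then, for any given $3\le r<m$, a $(b,r)$-separator tree of $G$.
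\end{theorem}

We shrink the graph by a factor $\poly(\tau)$ and run a slower algorithm on the result. Contraction arguments of this kind go back to Bodlaender \cite{Bod96}; see also \cite{KLS26}. The slower algorithm is the following.

\begin{lemma}[\cite{FLS18}]\label{lem:fls}
Given a graph on $n$ vertices and an integer $k$, in deterministic time $O(k^7n\log n)$ one can find a tree decomposition of width $O(k^2)$ or conclude that the treewidth is at least $k$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:tree}]
Try $k=2,4,8,\dots$, and move on whenever one of the bounds below fails. They all hold once $k>\tau$, because every simple minor of $G$ with $n'$ vertices then has at most $kn'$ edges. If $n\le k^7$, use a single bag and go to the last paragraph.

\emph{Contraction.} Repeatedly run a search among the unassigned vertices. If it reaches $k^7$ vertices, make them a \emph{cluster}. If it stops earlier, make them a \emph{fragment}. The set $X$ of clusters has size at most $n/k^7$. A fragment $z$ is adjacent only to clusters; call the set of these $N(z)$. The fragment is \emph{big} if $|N(z)|>2k$. By the edge bound for minors, there are at most $|X|$ big fragments.

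Start with $Y(x)=\emptyset$ for all $x$, and process the small fragments in turn. Contract $z$ into the cluster $x\in N(z)$ with the smallest $|Y(x)|$, and add $N(z)\setminus\{x\}$ to $Y(x)$. Contracting also the clusters and big fragments gives a minor $G'$ with at most $2n/k^7$ vertices, in which $x$ is adjacent to all of $Y(x)$.

Let $X_j$ be the set of clusters that end with $|Y(x)|\ge6kj$. If $x\in X_{j+1}$, then at least $4k$ elements were added to $Y(x)$ in steps that began with $|Y(x)|\ge6kj$. By the choice of $x$ in those steps, these elements lie in $X_j$. Counting the edges of $G'[X_j]$ gives $2k|X_{j+1}|\le k|X_j|$. Hence $|Y(x)|=O(k\log n)$ for all $x$.

\emph{Uncontraction.} Apply Lemma \ref{lem:fls} to $G'$, in $O(n\log n)$ time. Let $V_x$ be the vertex set of a cluster or fragment $x$, and let $V_x^+=V_x\cup\bigcup_{x'\in Y(x)}V_{x'}$. Replace each $x$ in each bag by $V_x^+$. For each small fragment $z$ contracted into $x$, attach a bag $V_z\cup V_x^+$ to a bag that contained $x$.

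This is a tree decomposition of $G$ of width $O(k^{10}\log n)$. Indeed, if $x'\in Y(x)$, then the subtrees of $x$ and $x'$ meet, so the bags containing $V_{x'}$ remain connected. We do not write out the new bags, but only assign each edge to a bag containing it. An edge touching a small fragment goes to that fragment's bag. An edge between $V_x$ and $V_{x'}$, possibly with $x=x'$, goes to the deeper of the topmost bags of $x$ and $x'$.

\emph{Balancing.} Hang each edge of $G$ as a leaf on its bag. Split nodes to make the tree subcubic, and suppress unnecessary nodes. Every tree edge now divides $E$ into two sets that share $O(k^{10}\log n)$ vertices. Recursively remove a tree edge that divides the current edge set in ratio at most $2:1$, until at most $r$ edges remain. The recursion has depth $O(\log m)$. The boundary of each set is covered by the shared vertices of the tree edges removed above it. Each level, including the computation of boundaries, takes $O(m)$ time.
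\end{proof}

\subsection{Cancelling cycles along a separator tree}

Fix a $(b,r)$-separator tree. Each leaf $H$ may own one \emph{arc} from $v$ to $v'$ for each pair of distinct $v,v'\in\partial H$. An arc has a real cost, a positive capacity, and a \emph{usage}, initially zero.

\begin{lemma}\label{lem:top}
There is a deterministic data structure that supports insertion of arcs, deletion of arcs (returning their usage), and an operation \textsc{Cancel}. This operation raises usages along closed walks of negative cost, without exceeding any capacity. It ends either by \emph{retiring} (deleting) an arc that is at least half used, or by reporting that the arcs contain no negative cycle. After $O(b^2)$ preprocessing per node, the time is $O(b^5)$ per inserted arc and $O(1)$ per call.
\end{lemma}

\begin{proof}
Suppose the arcs below a node contain no negative cycle. The node then stores a cheapest path for each ordered pair of its boundary vertices that can be joined. Ties are broken by the number of arcs, so these paths are simple. Each is stored as a list of at most $2b$ \emph{parts}, which are paths of the children, or arcs if the node is a leaf. The Floyd--Warshall algorithm on the boundaries of the children computes these paths in $O(b^3)$ time, or finds a negative cycle with at most $2b$ parts. In the second case the node stores the cycle, and its ancestors store a pointer to a stored cycle. An update takes $O(b^4)$ time.

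Let $Q=4b^3$, and let $\capa(P)$ be the least capacity of an arc on $P$. Each stored path has a pending amount, and each arc has a recorded amount. The usage of an arc is its recorded amount plus the pending amounts of the at most $b^3$ stored paths through it. To \emph{flush} a path is to move its pending amount to its parts. We flush $P$ whenever its pending amount reaches $\capa(P)/Q$. Before an update at a leaf, we also flush all paths stored at that leaf and its ancestors, from the top down. This costs $O(b^4)$.

\textsc{Cancel} retires an arc if its recorded amount is at least half its capacity. Otherwise, if a negative cycle $C$ is stored, it adds $\capa(C)/Q$ to each part of $C$ and repeats. After such a push, each arc is used to at most a fraction $1/2+b^3/Q+2b/Q\le1$ of its capacity.

Charge each push and each threshold flush to an arc of least capacity on the cycle or path. The event moves at least a $1/Q$ fraction of that arc's capacity. So an arc is charged for at most $Q$ pushes, and at most $Q$ flushes per level. Each event costs $O(b)$.
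\end{proof}

\section{Solution maintenance}

\subsection{Flows inside a leaf}

We use the dynamic min-ratio cycle data structure of Chen, Kyng, Liu, Meierhans and Probst Gutenberg. The \emph{ratio} of a closed walk is its gradient divided by its length, with edges counted as often as they are traversed.

\begin{theorem}[{\cite[Section 3]{CKL24}}]\label{thm:cycle}
There is a deterministic data structure with the following guarantees, for some $\kappa_0=\exp(O(\log^{167/168}r\log\log r))$. Its input is a graph with $O(r)$ edges, lengths in $[1,r^{O(1)}]$ and polynomially bounded gradients, undergoing $O(r)$ edge insertions and deletions. It explicitly maintains a forest that maps homomorphically into the graph, possibly collapsing some forest edges, with at most $\kappa_0$ copies of each edge. After each update it outputs a closed walk, given by at most $\kappa_0$ forest paths and further edges. The ratio of this walk is at most $1/\kappa_0$ times the minimum ratio of a circulation. The total time is $\kappa_0r$.
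\end{theorem}

Our lengths are not polynomially bounded in $r$, and we need to choose the multiples of the returned flows after a delay. The next lemma deals with both points.

\begin{lemma}\label{lem:local}
There is a deterministic data structure with the following guarantees, for some $\kappa=(\kappa_0\log r)^{O(1)}$. It is given a graph $H$ with at most $r$ edges, lengths $\ell^0>0$, gradients $g^0$, and $q\in[1/r,1]$. It handles up to $5r$ of the operations below in total time $\kappa r$, provided that $r^{-10}\le\ell_e/\ell_e^0\le r^{10}$ and $|g_e-g_e^0|\le r^{10}\ell_e^0$ throughout.
\begin{itemize}
\item \textsc{Update} changes the length and gradient of an edge.
\item \textsc{Cycle} returns a circulation $\pi$ with $\|\pi\|_\ell\le1$ and $g^\top\pi\le-q$, or certifies that $g^\top\Delta\ge-\kappa q\|\Delta\|_\ell$ for all circulations $\Delta$.
\item \textsc{Path}$(v,v')$, for connected $v\ne v'$, returns a $v$--$v'$ flow $\pi$ with $\|\pi\|_\ell\le1$ and value at least $1/(\kappa\dist_\ell(v,v'))$. It gives the value exactly, and $g^\top\pi$ up to an error $1/r$.
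\end{itemize}
The returned flows $\pi_1,\pi_2,\dots$ are implicit, and have the following further properties.
\begin{enumerate}
\item With each flow, the structure \emph{reports} some edges. The sum of $\ell_e|\pi_{i,e}|$ over the flows returned since $e$ was last reported or updated, including the current flow, is at most $4$. The first $k$ flows cause at most $\kappa k$ reports.
\item The user may \emph{commit} coefficients $t_i\in[0,\theta]$, for a fixed $\theta$, in order and with any delay. Once all flows so far are committed, $\sum_it_i\pi_{i,e}$ can be \emph{read} in time $\kappa$, up to an error $\theta/\ell_e$.
\item Any linear combination of the $\pi_i$ can be computed exactly in time $\kappa r$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Scales.} Put $\beta=r^{10}$ and $R=\beta^{12}$. Let $T$ be a minimum spanning forest for $\ell^0$. Choose $y$ so that $g^0-\B y$ vanishes on $T$, and work with $g'=g-\B y$. On $T$ we have $|g'_e|\le\beta\ell_e^0$.

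For an integer $j$, form $H_j$ as follows. Contract the edges of $T$ with $\ell_e^0<R^{j-1}$, and keep only the edges with $R^{j-1}\le\ell_e^0<R^{j+2}$. Give each kept edge the padded length $\ell_e+R^{j-1/2}$. All edges with $\ell^0_e<R^{j-1}$ have both ends in one contracted component. Two facts relate $H_j$ to $H$.

(a) A circulation or $v$--$v'$ flow in $H_j$, given by walks with $t$ edge traversals, extends uniquely to $H$ through the contracted edges. Each of these carries at most $2t$. The added part has length and absolute $g'$-gradient at most $2tr\beta R^{j-1}$, which is at most $\beta^{-4}$ times the padding. In particular, the padded length bounds the length in $H$.

(b) Let $C$ be a simple cycle or path in $H$ whose largest initial length lies in $[R^j,R^{j+2})$. Then $\ell(C)\ge R^j/\beta$, so $C$ projects to a walk in $H_j$ of length at most $2\ell(C)$. If $|g_e'|\le\beta^2\ell_e^0$ for all $e$, the projection changes the gradient by at most $\beta^{-4}\ell(C)$.

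Divide the lengths and gradients in $H_j$ by $R^{j-1/2}$, and take the disjoint union over $j$. This graph has at most $3r$ edges, with lengths in $[1,r^{O(1)}]$. We run two copies of Theorem \ref{thm:cycle} on it. The first uses $g'_e$ truncated to $\pm\beta^2\ell_e^0$, and the second uses zero gradients.

\emph{Cycles.} If some edge $e$ is truncated, its fundamental cycle in $T$ has length at most $r\beta\ell_e^0$ and absolute gradient at least $(\beta^2-r\beta)\ell_e^0$. Return it, suitably oriented and scaled. Otherwise consult the first copy. If its walk has ratio at most $-2q$, scale the walk to padded length $1$ and extend it by (a). If not, (b) shows that every simple cycle of $H$ has ratio at least $-5\kappa_0q$. The same then holds for every circulation.

\emph{Paths.} Choose $j$ so that the largest initial length on the $T$-path from $v$ to $v'$ lies in $[R^j,R^{j+1})$. Every $v$--$v'$ path has an edge of initial length at least $R^j$. A shortest one has no edge of initial length above $r\beta^2R^{j+1}$, so (b) applies to it. In the second copy, temporarily add to $H_j$ an edge $(v',v)$ of rescaled length $1$ and gradient $-1$. Without this edge, the returned walk is a $v$--$v'$ flow of padded length at most $4\kappa_0\dist_\ell(v,v')$ per unit of value. Scale and extend it as before.

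\emph{Reports.} Mirror $T$ and the two forests in dynamic trees \cite{ST83}. Path sums give lengths, values and gradients, up to the error in (a). Let $\kappa_1=O(\kappa_0)$ bound the number of copies of an edge. Each copy of $e$ has a counter for $\ell_e$ times the absolute flow sent through it. One more counter collects traversals outside the forests and the contents of removed copies.

Report $e$, and reset its counters, when a copy reaches $1/\kappa_1$ or the extra counter reaches $1$. Path additions and path minima detect this. Counters are also reset by updates. Each flow adds at most $1$ to the counters in total, and the uncounted parts from (a) total at most $5r\beta^{-4}$. This proves property 1.

\emph{Commits.} Log all forest changes and returned walks. A second set of dynamic trees replays the log as coefficients arrive, and adds the signed flows. The flow on a removed copy moves to an explicit accumulator. Summing over the copies of $e$ misses only the parts from (a), which contribute at most $5r\beta^{-2}\theta/\ell_e$. For property 3, replay the whole log. The missing parts are supported on $T$, so conservation determines them.
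\end{proof}

\subsection{A primal phase}

Take $b$ from Theorem \ref{thm:tree}, increased to a large constant if necessary. Put $L=b^8$ and $r=L^7$, and assume for now that $m>r$. Each leaf of the $(b,r)$-separator tree runs Lemma \ref{lem:local}, where $\kappa\le b$. For a large constant $C$, set
\[
q=\frac1{40\kappa^2},\qquad\delta=\frac q{30},\qquad\theta=\frac\delta{C\log r}.
\]
Start with $f=\hat f=a$ and $w_e=100$. To \emph{refresh} an edge, read its flow into $\hat f_e$ and update it to length $\hat\ell_e$ and gradient $\hat g_e$. Each leaf $H$ alternates between two modes.

\paragraph{Centering.}
Call \textsc{Cycle}. If it returns $\pi$, add $\theta\pi$ to $f$, commit this, refresh the reported edges, and repeat. If it returns a certificate, open a window. Before each call, check whether $r$ operations have been made since the structure was started. If so, compute $f$ on $H$ exactly and restart the structure with $\hat f=f$.

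\paragraph{Window.}
The values $\hat f$ and $\hat g$ are frozen. An edge that has been reported $k_e$ times in this window is given length
\[
\bar\ell_e=\hat\ell_e+k_e/\hat f_e=(\hat\omega_e+k_e)/\hat f_e.
\]
An \emph{offer of rank $i$} from $v$ to $v'$ is $\theta$ times the sum of the flows from $2^i$ calls to \textsc{Path}$(v,v')$. Such an offer $\Pi$ has $\size(\Pi)=2^i\theta$ and flow value $\val(\Pi)$. It is inserted into Lemma \ref{lem:top} as an arc of capacity $\val(\Pi)$ and cost
\[
\bigl(\hat g^\top\Pi+q\size(\Pi)\bigr)/\val(\Pi),
\]
using the computed approximation of $\hat g^\top\Pi$. By definition, raising the usage of this arc by $t$ adds $t\Pi/\val(\Pi)$ to $f$.

The window begins with an offer of rank $0$ for each ordered pair of boundary vertices connected in $H$. A retired offer is replaced by one of the next rank. As soon as the \textsc{Path} calls and reports of the window number at least $L$ together, the window \emph{closes}. We then delete its arcs, commit its flows according to their usages, refresh all edges reported in it, and return to centering.

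\paragraph{Main loop.}
Whenever all leaves have open windows with all offers in place, call \textsc{Cancel}. If it finds no negative cycle, declare a checkpoint with $S=\{e:k_e>\hat\omega_e\}$. Then close all windows, set $w_e=L^2$ for $e\in S$, and refresh these edges. Stop after $N=123L^2$ checkpoints.

\begin{lemma}\label{lem:inv}
At all times $f$ is feasible, $|f_e-\hat f_e|\le\delta\hat f_e$ for all $e$, and the hypotheses of Lemma \ref{lem:local} hold.
\end{lemma}

\begin{proof}
We argue by induction over time. Every change to $f$ is a circulation. A refresh has error $O(\theta\hat f_e)$, and $f_e$ moves by at most $4\theta/\hat\ell_e\le\theta\hat f_e$ up to the next report of $e$. After its $k$-th report in a window, and up to the next, the offers place at most $4\theta\hat f_e/(\hat\omega_e+k)$ on $e$. Summing over $k<L$ gives $O(\theta\log L)\hat f_e\le\delta\hat f_e$. In particular $f>0$.

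There are at most $4r$ operations from one call to \textsc{Cycle} to the next, so at most $5r$ between restarts. Since $|d(1/x_e)|\le\ell_e|df_e|/w_e$, the value $1/x_e$ changes by at most $r$ between restarts. Also $a_e\ell_e$ lies between $(1+1/x_e)^2/2$ and $r(1+1/x_e)^2$, and $\bar\ell_e\le r\hat\ell_e$. So lengths change by a factor $O(r^4)$. Finally, $\hat g_e+\hat\ell_e$ is constant, which gives the condition on gradients.
\end{proof}

\begin{lemma}\label{lem:check}
The declared checkpoints satisfy Definition \ref{def:check} and have disjoint stale sets. The weight increases raise $\Phi$ by at most $m$ in total.
\end{lemma}

\begin{proof}
Let $P$ be a path in a leaf $H$ between distinct boundary vertices $v,v'$, and let $\Pi$ be the current offer for this pair. Lengths only grow during a window, so
\[
\nu:=\size(\Pi)/\val(\Pi)\le\kappa\dist_{\bar\ell}(v,v')\le\kappa\bar\ell(P).
\]
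The unit flow on $P$ minus $\Pi/\val(\Pi)$ is a circulation in $H$. The certificate that opened the window therefore gives
\[
\hat g(P)\ge\operatorname{cost}(\Pi)-(q+1/r)\nu-\kappa q(\bar\ell(P)+\nu)\ge\operatorname{cost}(\Pi)-\bar\ell(P)/10.
\]
A simple cycle of $G$ either lies in one leaf, where the certificate applies directly, or splits into such paths. In the second case the corresponding arcs form a closed walk, whose cost is nonnegative. Decomposing a circulation $\Delta$ into cycles gives $\hat g^\top\Delta\ge-\|\Delta\|_{\bar\ell}/10$.

Outside $S$ we have $\bar\ell_e\le2\hat\ell_e$. On $S$ we have $\hat\omega_e<k_e<L$, so $\bar\ell_e\le2L/\hat f_e$ and $\hat x_e\ge1/L$. With \eqref{eq:stable}, this gives the checkpoint inequality and $x_e\ge1/(2L)$ on $S$.

Once $w_e=L^2$, we have $\hat\omega_e\ge2L$, so $e$ is never stale again. Each of the at most $3m/r$ leaves has fewer than $L$ stale edges per checkpoint. Each of these raises $\Phi$, and also $\sum_ew_e$, by at most $2L^3$. The total is at most $(3m/r)\cdot N\cdot2L^4\le m$.
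\end{proof}

\begin{theorem}\label{thm:primalphase}
A $\mu$-good flow can be turned into a $(3\mu/4)$-good flow in deterministic time $m\kappa^{O(1)}$.
\end{theorem}

\begin{proof}
Initially $\Phi=O(m)$, and always $\Phi\ge0$. By Lemma \ref{lem:check}, the total decrease of $\Phi$ is $O(m)$.

By \eqref{eq:stable}, a centering step lowers $\Phi$ by at least $q\theta/2$. Consider a push by \textsc{Cancel} that uses a fraction $t_\Pi$ of each offer $\Pi$. It has negative cost, so it changes $\Phi$ by at most
\[
\sum_\Pi t_\Pi\size(\Pi)\,(-q+1/r+3\delta)\le-\frac q2\sum_\Pi t_\Pi\size(\Pi).
\]
Retired offers are at least half used. Hence the centering steps and the \textsc{Path} calls of retired offers number at most $J=O(m/(q\theta))$.

Let $Y$ be the number of windows. The last offer for a pair in a window uses either one call or at most twice as many as its retired predecessor. So at most $3J+b^2Y$ flows are returned, and there are at most $\kappa$ times as many reports. Checkpoints close at most $3mN/r\le m/L$ windows. Every other closed window contains at least $L$ calls and reports, and at most $3m/r$ windows are open at any time. Thus
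\[
LY\le2m+2\kappa(3J+b^2Y).
\]
Since $L\ge4\kappa b^2$, we get $LY=O(\kappa J)$.

The leaves therefore perform $O(\kappa J)$ operations, in total time $O(\kappa^2J)$ including restarts. Lemma \ref{lem:top} receives $O(Yb^2\log L)$ arcs and takes time $O(Yb^7\log L)=O(LY)$.

A flow added between checkpoints $t-1$ and $t$ enters the average of the checkpoints with the extra factor $(N-t+1)/N$. We accumulate this average by property 3 of Lemma \ref{lem:local}, at each restart and at the end. Lemma \ref{lem:avg} completes the proof.

If $m\le r$, treat $G$ as a single leaf and use Lemma \ref{lem:local} with size $m$. Centering alone then produces a checkpoint with $S=\emptyset$, within the same time bound.
\end{proof}

\subsection{A dual phase}

We use two known data structures. In this subsection $\kappa$ is the parameter of the first one.

\begin{theorem}[{\cite[Definition 5.2, Theorem 5.4]{BCK24}}]\label{thm:cut}
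There is a deterministic data structure with the following guarantees, for some $\kappa=\exp(O(\log^{5/6}n\log\log n))$. It is given a graph of size $n^{O(1)}$ with polynomially bounded capacities $U$, a polynomially bounded vertex gradient $g$ summing to zero, potentials $y$, and a threshold $\theta$. It supports inserting and deleting an edge, moving gradient from one vertex to another, and reading $y_v$.

It maintains an implicit vertex set $C$, the number $g(C)$, and a number $U_C\ge U(\partial C)$ such that
\[
g(C)/U_C\le\kappa^{-1}\min_{C'}g(C')/U(\partial C').
\]
Here $U(\partial C)$ is the capacity of the cut. A \emph{toggle} adds a given $t\le1/U_C$ to $y$ on $C$. It returns a set containing every edge whose capacity times potential difference has changed by at least $\theta$ since the edge was inserted or last returned. Operations take amortized time $\kappa$, and $k$ toggles return at most $\kappa k/\theta$ edges.
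\end{theorem}

\begin{theorem}[\cite{SW19,BBG22}]\label{thm:exp}
For some $K=\log^{O(1)}n$, the edges of a multigraph undergoing adaptively chosen insertions and deletions can be kept partitioned, with high probability, into graphs of conductance at least $1/K$, called expanders. Each vertex lies in at most $K$ expanders. Once created, an expander only loses edges. The amortized time per update is at most $K$, as is the amortized number of edges entering or leaving expanders.
\end{theorem}

The bound per vertex comes from the construction, which keeps $O(\log n)$ batches of edges, each split into $O(\log n)$ families of vertex-disjoint expanders. For a vertex vector $\Delta$ and an edge $e$, let $|\Delta_e|$ be the absolute difference across $e$. If $\Delta_X$ is a degree-weighted median of $\Delta$ on an expander $X$, integrating over level sets gives
\begin{equation}\label{eq:poincare}
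\sum_v\deg_X(v)|\Delta_v-\Delta_X|\le K\sum_{e\in X}|\Delta_e|.
\end{equation}

Set $W=\kappa^5$. Let $\Lambda$ be a large constant multiple of $\lambda$, and then let $\eta$ be a sufficiently small constant multiple of $\eps/(K^2\lambda\Lambda)$. Put $q=\eta/\kappa$ and $\theta=q/(16\Lambda)$.

\paragraph{Expanders.}
Group the edges by $\lfloor\log_2a_e\rfloor$ and decompose each group into \emph{base} expanders, fixed for the phase. For a base expander $X$, choose $a_X$ with $a_X\le a_e<2a_X$ on $X$. Declare $e\in X$ thin if one of its ends has $\deg_X<W$. There are $O(nWK\lambda)$ thin edges. So $W|E_0|\le\delta\bar m$ holds for some $\bar m=m+\Ot(nW^2)$.

Each other edge has an approximate slack $\bar s_e$, defined below, and a \emph{level} $i_e$. Initially $i_e=\lfloor\log_2(1+p_e(\bar s_e))\rfloor$. We reset it by the same formula whenever $1+p_e(\bar s_e)$ leaves $[2^{i_e-1},2^{i_e+2}]$. Call $2^{i_e}$ the weight of $e$. For each $X$ and each of the $O(\lambda)$ levels $i$, Theorem \ref{thm:exp} partitions the level-$i$ edges of $X$ into \emph{dynamic} expanders. A vertex $v$ is \emph{high} in such an expander $Y$ if $2^i\deg_Y(v)\ge W$.

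\paragraph{Links.}
Give each expander a new center vertex. A \emph{link} joins the center of a base expander $X$ to each $v$ with $\deg_X(v)\ge W$. A link also joins the center of a dynamic expander to each of its high vertices. The \emph{route} of an edge $e\in Y\subseteq X$ consists of the two links from its ends to the center of $Y$ if both ends are high. Otherwise it consists of the two links to the center of $X$.

A link $\alpha$ belonging to $X$, or to a dynamic expander inside $X$, has scale $a_\alpha=a_X$. Let $\load(\alpha)$ be the total weight of the edges routed through it. The link has a weight $\omega_\alpha$ between $W+\load(\alpha)$ and $4(W+\load(\alpha))$. At creation, and whenever this fails, we set $\omega_\alpha=2(W+\load(\alpha))$.

\begin{lemma}\label{lem:links}
Suppose $2^{i_e}=O(1+p_e)$ for all $e\notin E_0$. Then every $\Delta\in\mathbb R^V$ extends to the centers so that
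\[
\sum_\alpha\frac{\omega_\alpha}{a_\alpha}|\Delta_\alpha|\le O(K^2\lambda)\sum_e\frac{1+p_e}{a_e}|\Delta_e|.
\]
\end{lemma}

\begin{proof}
Give each center the median of its expander, and consider one base expander $X$. A link from $v$ to a level-$i$ expander $Y$ has $\omega_\alpha\le8\cdot2^i\deg_Y(v)$, so \eqref{eq:poincare} for $Y$ bounds these links.

For links to the center of $X$, the term $W\le\deg_X(v)$ is bounded by \eqref{eq:poincare} for $X$. An edge $e$ routed through this center has an end $v$ that is not high. Its contribution to the load terms is at most $2^{i_e}(|\Delta_e|+2|\Delta_v-\Delta_X|)$. A vertex lies in $O(K\lambda)$ dynamic expanders inside $X$. So the edges assigned to $v$ in this way have total weight $O(K\lambda W)\le O(K\lambda)\deg_X(v)$. Apply \eqref{eq:poincare} for $X$ once more.
\end{proof}

\paragraph{The model.}
Extend $y$ to the centers. Each link has an \emph{anchor}, which is a recorded value of the potential difference across it. Let $\xi_\alpha$ be the current difference minus the anchor. A new link starts with $\xi_\alpha=0$. Define $\bar s_e$ to be the value that $s_e$ would have if both links on its route were at their anchors. The algorithm decreases
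\[
\Psi(y)=\sum_{e\in E_0}\varphi_e(s_e)+\sum_{e\notin E_0}\bigl(\varphi_e(\bar s_e)+\varphi_e'(\bar s_e)(s_e-\bar s_e)\bigr)+\Lambda\sum_\alpha\omega_\alpha\frac{\xi_\alpha^2}{a_\alpha^2}.
\]
We will maintain $|\xi_\alpha|\le2\eta a_\alpha$. Then $|s_e-\bar s_e|\le4\eta a_e$, and $1+p_e=\Theta(2^{i_e})$ between $s_e$ and $\bar s_e$. The linear term of $e$ is therefore below $\varphi_e(s_e)$ by at most
\begin{equation}\label{eq:lin}
O(\lambda)\,2^{i_e}\sum_{\alpha\text{ on the route of }e}\xi_\alpha^2/a_\alpha^2=O(\lambda\eta^2)\,2^{i_e}.
\end{equation}
Since $\omega_\alpha\ge\load(\alpha)$, the choice of $\Lambda$ gives $\Psi\ge\Phi$.

\paragraph{The algorithm.}
Run Theorem \ref{thm:cut} on the graph whose edges are the links and the thin edges. We call these its \emph{members}. A link has radius $a_\alpha$ and capacity $U_\alpha=\omega_\alpha/a_\alpha$. A thin edge has radius $\hat\rho_e$, the value of $\rho_e$ at its last refresh, and capacity $W/\hat\rho_e$. The structure holds an approximation $\tilde g$ of $\nabla\Psi$, which starts out exact. Capacities and gradients are divided by $W$ before being passed to it. In the unscaled units, we repeat the following while $\tilde g(C)\le-qU_C$.
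\begin{enumerate}
\item Toggle $C$ by $\theta W/U_C$.
\item \emph{Refresh} each returned member. Read its potential difference, and update the gradient of its own term in $\Psi$. For a thin edge, also update its capacity. For a link with $|\xi_\alpha|\ge\eta a_\alpha$, move the anchor so that $\xi_\alpha=0$; this is an \emph{anchor event}.
\item Update the affected values $\bar s_e$, levels, expanders, routes and link weights, until all are consistent. A link is refreshed whenever its weight is reset.
\item Record each change of $\varphi_e'(\bar s_e)$ as a flow along the current route of $e$, in buffers on its two links. Pass a buffer on to $\tilde g$ when it exceeds $qU_\alpha/4$ in absolute value, or when its link is deleted or reweighted.
\end{enumerate}
Step 3 terminates, because at fixed $y$ each edge changes level at most once.

\begin{theorem}\label{thm:dualphase}
With high probability, the algorithm stops in $\Ot(\bar m)$ time at potentials satisfying \eqref{eq:stationary}.
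\end{theorem}

\begin{proof}
\emph{Accuracy.} Every member has capacity at least $W$ divided by its radius. It therefore moves by at most $2\theta$ times its radius between refreshes. This maintains $|\xi_\alpha|\le2\eta a_\alpha$. It also shows that the gradient of the member's own term is outdated by at most $4\Lambda\theta U_\alpha=qU_\alpha/4$. Including the buffers, $\nabla\Psi-\tilde g$ is the divergence of a flow that is at most $qU_\alpha/2$ on each member. This holds throughout each toggle, so a toggle lowers $\Psi$ by at least $q\theta W/2$.

At termination, every cut has ratio at least $-\kappa q=-\eta$. Also $\tilde g$ sums to zero on each component of the member graph. Integrating over level sets gives $\tilde g^\top\Delta\ge-\eta\sum_\alpha U_\alpha|\Delta_\alpha|$ for all $\Delta$, where the sum is over members.

The difference $\nabla\Phi-\nabla\Psi$ comes from the quadratic terms and from the errors $\varphi'_e(s_e)-\varphi_e'(\bar s_e)=O(\lambda\eta)2^{i_e}/a_e$. It is the divergence of a flow of size $O(\Lambda\eta)U_\alpha$ on each link. Hence $\nabla\Phi^\top\Delta\ge-O(\Lambda\eta)\sum_\alpha U_\alpha|\Delta_\alpha|$. Thin edges have capacity at most $2p_e/a_e$, so Lemma \ref{lem:links} and the choice of $\eta$ give \eqref{eq:stationary}.

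\emph{Counting changes.} Consider any initial part of the run. Let $A$ be the sum of $\omega_\alpha$ over its anchor events. Let $R$ be $m$ plus the total weight of insertions and deletions in the dynamic decompositions.

The edges entering or leaving dynamic expanders have total weight $O(KR)$. While an edge stays in one expander, its route changes at most once, because degrees only decrease. So the route changes have total weight $O(KR)$, and this also bounds the total variation of the loads. A link weight is reset only after its load has changed by $\Omega(\omega_\alpha)$. A new link has weight at most a constant times the weighted degree of its vertex in its expander. Therefore link weights increase by $O(KR)$ in total, and there are $O(KR/W)$ creations, deletions and resets of links.

The changes to the values $\bar s_e$ have total weight at most $A+O(KR)$. Each moves $\bar s_e$ by at most $8\eta a_e$. So each level change of $e$ is preceded by $\Omega(1/(\lambda\eta))$ of them at the old level, and it changes the weight of $e$ by a constant factor. Thus $R=O(m)+O(\lambda\eta)(A+KR)$. As $K\lambda\eta$ is small, this gives
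\begin{equation}\label{eq:recourse}
KR=O(Km)+O(K\lambda\eta)A.
\end{equation}

An anchor event removes at least $\Lambda\eta^2\omega_\alpha$ from $\Psi$. By \eqref{eq:lin}, a change of $\bar s_e$ adds at most $O(\lambda\eta^2)2^{i_e}$. Raising a link weight by $t$ adds at most $4\Lambda\eta^2t$. By \eqref{eq:recourse} and the choices of $\Lambda$ and $\eta$, after $k$ toggles we have
\[
\Psi\le\Phi(y^0)-kq\theta W/2-\Lambda\eta^2A/2+O(m).
\]
On the other hand, $\Psi\ge\Phi\ge\Phi(y^0)+\Gamma(y)/2-O(\bar m)$ by Lemma \ref{lem:range}. Hence $A$ and $KR$ are $\Ot(\bar m)$, and $k=\Ot(\kappa^2\bar m/W)$. Also $\Gamma(y)=O(\bar m)$, so all capacities and gradients stay polynomially bounded.

\emph{Time.} Every edge has weight at least $1$, so the work outside Theorem \ref{thm:cut} is $\Ot(m+A+KR)=\Ot(\bar m)$. That structure starts with $O(\bar m/W)$ members, and with a pool of $\Ot(\bar m/W)$ isolated vertices for future centers that have links. The toggles return $\kappa k/\theta=\Ot(\kappa^4\bar m/W)$ members.

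A change of $\bar s_e$ adds $O(\lambda\eta)2^{i_e}/a_e$ to two buffers, and an overflow needs at least $qW/(4a_\alpha)$. So there are $\Ot(\kappa\bar m/W)$ overflows. Altogether, including the final reading of $y$, the structure takes time $\Ot(\kappa^5\bar m/W+\kappa n)=\Ot(\bar m)$.
\end{proof}

\section{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Form the uncapacitated instance of Section \ref{sec:primal} and its initial good flow. Compute $b$ and, if $m>r=b^{56}$, the separator tree of Theorem \ref{thm:tree}. After $O(\log(mM))$ applications of Theorem \ref{thm:primalphase}, the flow costs less than the optimum plus $1$. It can be rounded deterministically in $O(m\log m)$ time to an integral flow of no larger cost \cite{KP15}, and that flow is optimal.

The total time is $m\kappa^{O(1)}\log(mM)+O(m\log m\log(2\tau))$. Since $\log r=O(\log(\tau\log m))$, this is the stated bound.
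\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dense}]
Form the instance of Section \ref{sec:dual}. Scale and randomly perturb its costs as in \cite{DS08}. The costs remain polynomially bounded integers. With probability at least $1/2$, the optimal flow $f^*$ is then unique, and it is optimal for the original costs. Assume that this happens. Call $e$ \emph{free} if $0<f_e^*<u_e$. By uniqueness, the free edges form a forest.

Every simple residual cycle has cost at least $1$, except for one that traverses a single free edge in both directions. So lowering the cost of the residual arc of each non-free edge by $1/n$ creates no negative cycle. Shortest-path potentials for the lowered costs give a minimizer $y^*$ of $F$ with $|s_e(y^*)|\ge1/n$ on every non-free edge.

Let $Z=80\lambda^2\bar mn$. By Theorem \ref{thm:dualphase} and Lemma \ref{lem:dualstep}, $O(\log^2n)$ phases produce $\mu$-good potentials $y$ with $10\bar m\mu<1/(2Z)$. Applying \eqref{eq:central} to $y^*$ shows that
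\[
|s_e(y)|\ge1/Z-\mu>1/(2Z)\qquad\text{for every non-free edge }e.
\]
Each term of \eqref{eq:gap} is below $1/(2Z)$. The term of a free edge is at least $2|s_e(y)|$, so $|s_e(y)|<1/(4Z)$ for such edges. For the same reason, a non-free edge has $f_e^*=0$ if $s_e(y)>0$, and $f_e^*=u_e$ if $s_e(y)<0$. We thus know the free edges and the flow on all other edges. Conservation determines the flow on the forest.

Repeat with $O(\log n)$ independent perturbations, and output the cheapest feasible flow found. The total time is $\Ot(\bar m)=\Ot(m+n\kappa^{10})$, with $\kappa$ as in Theorem \ref{thm:cut}.
\end{proof}

\end{document}
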